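# Heavy rigid balls in a Navier–Stokes fluid: the sharp density threshold for Brinkman's law and a derivation of the Vlasov–Navier–Stokes system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study about $\varepsilon^{-3}$ rigid balls of radius $\varepsilon^3$ and density $\varrho_S$ moving freely in a three-dimensional Navier–Stokes fluid. Bravin, Feireisl, Roy and Zarnescu obtained the Navier–Stokes–Brinkman system in the limit when $\varrho_S\varepsilon^{19/2}\to\infty$. We prove their theorem under the condition $\varrho_S\varepsilon^{7}\to\infty$. For well-prepared data, and as long as the limit is regular, we show that $\varrho_S\varepsilon^6\to\infty$ suffices, and that this is sharp. At the critical density $\varrho_S\sim\varepsilon^{-6}$ we derive the Vlasov–Navier–Stokes system from the full fluid–rigid body problem. This covers both monokinetic data and general bounded, compactly supported kinetic data. In the kinetic case the particles are sampled independently, and a vanishing fraction of them is then shifted by $o(N^{-1/2})$.

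## 1. Introduction

### 1.1 The problem

Let $\Omega\subset\mathbb R^3$ be a bounded domain of class $C^{2+\nu}$ and let $T<\infty$. A fluid of density and viscosity one surrounds $N$ balls $B_i=B(h_i(t),r)$ of density $\varrho_S>1$. Put
$$r=\varepsilon^3,\qquad \kappa=6\pi r,\qquad \lambda=\tfrac29(\varrho_S-1)r^2 .$$
Then $\lambda\kappa=(\varrho_S-1)|B_i|$. Let $\varrho=\varrho_S$ on the balls and $\varrho=1$ elsewhere.

We use the weak solutions of [1]; see [10] for their existence. The centres $h_i$ are Lipschitz, with $V_i=\dot h_i$. The velocity $u\in L^\infty(0,T;L^2)\cap L^2(0,T;H_0^1)$ is solenoidal and equals $V_i+\omega_i\times(x-h_i)$ on $B_i$. It satisfies
$$\int_0^T\!\!\int_\Omega \varrho u\cdot(\partial_t\varphi+u\cdot\nabla\varphi)-\nabla u:\nabla\varphi=-\int_\Omega\varrho^0u^0\cdot\varphi(0)$$
for all solenoidal $\varphi\in C_c^1([0,T)\times\Omega)$ that are rigid near the balls. For a.e. $t$,
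$$\tfrac12\|u(t)\|_2^2+\tfrac{\lambda\kappa}2\sum_i\big(|V_i|^2+\tfrac25r^2|\omega_i|^2\big)+\int_0^t\|\nabla u\|_2^2\le E^0:=\tfrac12\int_\Omega\varrho^0|u^0|^2. \tag{1.1}$$
A superscript $0$ denotes initial data, and $u^0$ is rigid on each ball.

The two limit systems carry the conditions $\operatorname{div}\bar u=0$ and $\bar u|_{\partial\Omega}=0$. They are the Brinkman system
$$\partial_t\bar u+\bar u\cdot\nabla\bar u-\Delta\bar u+\nabla\Pi=-\rho_0\bar u \tag{B}$$
and the Vlasov–Navier–Stokes system
$$\begin{aligned}&\partial_t\bar u+\bar u\cdot\nabla\bar u-\Delta\bar u+\nabla\Pi=\bar g:=\int(v-\bar u)f\,dv,\\ &\partial_tf+v\cdot\nabla_xf+\lambda^{-1}\operatorname{div}_v((\bar u-v)f)=0.\end{aligned} \tag{VNS}$$

### 1.2 Previous results

For fixed obstacles or prescribed velocities, Brinkman's force was derived in [6, 7, 8], among other works.

For freely moving balls in a Navier–Stokes fluid with $N\sim1/r$, the best result I know is that of Bravin, Feireisl, Roy and Zarnescu [1]. They obtain (B) for $\varepsilon$-separated balls when $\varrho_S\varepsilon^{19/2}\to\infty$ and $\max_i|V_i^0|=o(\varepsilon^2)$. Their later paper [2] allows collisions, but it requires $N=o(r^{-3/5})$ and there is no friction in the limit.

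At the critical density, the available results concern quasi-static Stokes flow. Höfer and Schubert [4] derive the Vlasov–Stokes equation perturbatively, as the particle inertia tends to zero. Höfer, Mecherbet and Schubert [5] treat fixed inertia for non-rotating spheres and monokinetic data. Their time interval may be shorter than the lifespan of the limit.

Systems of type (VNS) have been derived from particle models with a postulated drag law [9, 11] and from Boltzmann equations [12]. To my knowledge (VNS) has not been derived from rigid bodies in a fluid, and the non-monokinetic case with fixed inertia has not been treated even for Stokes flow. See the introduction of [5].

### 1.3 New results

Call the initial positions *separated* if, for a fixed $c_0>0$,
$$|h_i^0-h_j^0|\ge c_0\varepsilon\quad(i\ne j),\qquad \operatorname{dist}(h_i^0,\partial\Omega)\ge c_0\varepsilon .$$
Along a subsequence, $\kappa\sum_i\delta_{h_i^0}$ then converges weakly to some $\rho_0\in L^\infty(\Omega)$. In the notation of [1], $\rho_0=6\pi\mathfrak R$.

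**Theorem 1 (finite-energy data).** *Let the initial positions be separated, let $E^0$ be bounded, and assume*
$$\varrho_S\varepsilon^7\to\infty,\qquad \max_i|V_i^0|=o(\varepsilon).$$
*Then any weak solutions satisfy $\max_i\|V_i\|_{L^\infty(0,T)}=o(\varepsilon)$. Along a subsequence, $u\to\bar u$ in $L^2((0,T)\times\Omega)$ and weakly in $L^2(0,T;H^1_0)$, where $\bar u$ is a weak solution of* (B) *whose initial value is the weak limit of $u^0$.*

This contains the fluid–structure theorem of [1]. To state the other results we need some notation.

Fields $b\in C([0,T];C^1(\overline\Omega))$ are extended to $\mathbb R^3$ by a fixed linear extension operator that is bounded in $C^0$ and in $C^1$. For $\lambda\in(0,\infty]$, let $Z_t^b=(X_t^b,W_t^b)$ be the flow on $\mathbb R^6$ of
$$\dot X=W,\qquad \dot W=\lambda^{-1}(b(t,X)-W).$$

Fix a solenoidal $u_0\in C^2(\overline\Omega)$ vanishing on $\partial\Omega$, and let $f_0$ be a compactly supported finite measure. A solution of (VNS) with data $(u_0,f_0)$ is *regular* on $[0,T]$ if:

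- $\bar u\in W^{2,1}_p((0,T)\times\Omega)$ for all $p<\infty$;
- $f(t)=(Z_t^{\bar u})_\#f_0$;
- the spatial marginal of $f$ is a bounded function on $(0,T)\times\Omega$.

For the data considered below, solutions with all the required properties exist at least for small $T$ (Remark 7).

We measure the preparation of the data by
$$\mathcal I^2=\|u^0-u_0\|_2^2+\lambda r^3\sum_i|\omega_i^0|^2 .$$
In both theorems below there are data with $\mathcal I=O(r)$; see §2.1.

**Theorem 2 (monokinetic data and the sharp threshold).** *Let $\lambda\to\lambda_*\in(0,\infty]$. Let the initial positions be separated, with $\kappa\sum_i\delta_{h_i^0}\rightharpoonup\rho_0$. Let $v_0$ be Lipschitz on $\overline\Omega$ and zero on $\partial\Omega$, and assume*
$$\max_i|V_i^0-v_0(h_i^0)|=o(\varepsilon),\qquad \mathcal I=o(\varepsilon^{3/2}).$$
*Let $(\bar u,f)$ be a regular solution of* (VNS) *on $[0,T]$ with parameter $\lambda_*$ and $f_0=\rho_0(x)\delta_{v=v_0(x)}$. Suppose that its flow $\bar Z_t=(\bar X_t,\bar W_t)$ satisfies, for some $c_1>0$,*
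$$|\bar X_t(x,v_0(x))-\bar X_t(x',v_0(x'))|\ge c_1|x-x'|\qquad(x,x'\in\overline\Omega,\ t\le T). \tag{1.2}$$
*Then any weak solutions satisfy*
$$\|u-\bar u\|_{L^\infty L^2}+\max_i\|(h_i,V_i)-\bar Z_t(h_i^0,V_i^0)\|_{L^\infty(0,T)}\to0 .$$
*In particular, for $v_0=0$:*

*(a) If $\varrho_S\varepsilon^6\to\infty$, then $u$ converges to the solution of* (B) *on every interval on which that solution is regular.*

*(b) If $\varrho_S\varepsilon^6$ has a finite positive limit and $\rho_0u_0\not\equiv0$, then $u$ converges for short times, and the limit does not solve* (B).

**Theorem 3 (kinetic data).** *Fix $\lambda\in(0,\infty)$. Let $f_0\ge0$ be bounded and compactly supported in $\Omega\times\mathbb R^3$, with mass $\gamma>0$. Let $(\bar u,f)$ be a regular solution of* (VNS) *on $[0,T]$ such that the spatial support of $f$ stays in a compact subset of $\Omega$. Put $r=\gamma/(6\pi N)$, and let $\zeta_1,\dots,\zeta_N\in\mathbb R^6$ be independent with law $f_0/\gamma$.*

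*With probability tending to one, there are points $\zeta_i'$ with*
$$\#\{i:\zeta_i'\ne\zeta_i\}\le N^{0.97},\qquad\max_i|\zeta_i'-\zeta_i|\le N^{-0.51},$$
*for which the following holds. Every weak solution with $(h_i^0,V_i^0)=\zeta_i'$ and $\mathcal I\le N^{-2/3}$ is free of collisions on $[0,T]$ and satisfies*
$$\|u-\bar u\|_{L^\infty L^2}+\max_i\|(h_i,V_i)-Z^{\bar u}_t(\zeta_i)\|_{L^\infty(0,T)}\le CN^{-1/2}\log N .$$

By the law of large numbers, it follows that $\frac\gamma N\sum_i\delta_{(h_i,V_i)}$ converges weakly to $f(t)$ in probability.

Two questions remain open here. We do not treat merely finite-energy data in the range $\varepsilon^{-6}\ll\varrho_S\lesssim\varepsilon^{-7}$. We also do not treat the unmodified sample in Theorem 3.

The main step is Proposition 8, which compares every weak solution, particle by particle, with a model in which the drag forces are smoothed. For kinetic data a typical particle passes within $N^{-1/2}$ of another one. The comparison is accurate to about $N^{-0.53}$, which is below this distance.

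Throughout, $\varepsilon$ is small, and constants do not depend on $\varepsilon$, $N$, the particle index or the weak solution. Statements about weak solutions hold for a.e. $t$.

## 2. Tools

Fix a smooth function $\chi$ equal to $1$ on $[0,3/4]$ and to $0$ on $[7/8,\infty)$. Write $\hat B_i=B(h_i,2r)$ and $D_i=\partial_t+V_i\cdot\nabla$.

### 2.1 Local corrections

For $v$ solenoidal on $\hat B_i$, put $y=x-h_i$ and $\mathsf A=\int_0^1s\,v(h_i+sy)\times y\,ds$. Then $\operatorname{curl}\mathsf A=v$. Define
$$\mathcal C_iv=\operatorname{curl}\big(\chi(|y|/2r)\mathsf A\big)=\chi(|y|/2r)v+\nabla[\chi(|y|/2r)]\times\mathsf A .$$
This field is solenoidal, is supported in $\hat B_i$, and equals $v$ on $B(h_i,3r/2)$. The operator $\mathcal C_i$ commutes with $D_i$. By Minkowski's inequality, for $2\le q\le\infty$,
$$\|\mathcal C_iv\|_q\le C\|v\|_{L^q(\hat B_i)},\qquad \|\nabla\mathcal C_iv\|_q\le C\|\nabla v\|_{L^q(\hat B_i)}+Cr^{-1}\|v\|_{L^q(\hat B_i)}. \tag{2.1}$$
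For example, $u^0=u_0-\sum_i\mathcal C_i(u_0-V_i^0)$ has $\mathcal I\le C(Nr^3)^{1/2}\le Cr$.

### 2.2 Test functions

Suppose the balls $B(h_i,4r)$ are disjoint and contained in $\Omega$ on $[0,T']$. Let $\varphi\in L^\infty(0,T';H_0^1)\cap H^1(0,T';L^2)$ be solenoidal and equal to a vector $a_i(t)$ on each $B_i$. Then
$$\Big[\int u\cdot\varphi+\lambda\kappa\sum_iV_i\cdot a_i\Big]_0^t=\int_0^t\Big(\int u\cdot(\partial_t\varphi+u\cdot\nabla\varphi)-\int\nabla u:\nabla\varphi+\lambda\kappa\sum_iV_i\cdot\dot a_i\Big). \tag{2.2}$$

To see this, it suffices to approximate $\varphi$ in $L^4H^1\cap H^1L^2$ by test functions that are constant near the balls. Write $\varphi=\sum\mathcal C_ia_i+\sum\mathcal C_i(\varphi-a_i)+\varphi'$. In the first sum, mollify $h_i$ and $a_i$ in time. Each term of the second sum, viewed in the frame of $h_i$, is a solenoidal $H^1_0$ field on a fixed annulus. Approximate it there by smooth compactly supported solenoidal fields, and then mollify $h_i$. The field $\varphi'$ vanishes near the balls, so a partition of unity in time reduces its approximation to fixed fluid domains.

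### 2.3 Truncated Stokes flows

Let $\beta(s)=\frac12$ for $s\le r$ and $\beta(s)=\frac{3r}{4s}-\frac{r^3}{4s^3}$ for $s\ge r$. Stokes' flow around a ball moving with velocity $a$ is $K(y)a=\operatorname{curl}(\beta(|y|)\,a\times y)$. Its pressure is $Q=\frac{3r}2\frac{a\cdot y}{|y|^3}1_{|y|>r}$, and
$$-\Delta(Ka)+\nabla Q=\kappa a\mu_r,$$
where $\mu_r$ is the uniform probability measure on $\{|y|=r\}$.

For $R\ge4r$ put $K_R(y)a=\operatorname{curl}(\chi(|y|/R)\beta(|y|)\,a\times y)$. Then $K_R$ is supported in $B(0,R)$, equals the identity on $B(0,r)$, and satisfies
$$|K_R|\le\frac{Cr}{r+|y|},\qquad|\nabla K_R|\le\frac{Cr}{(r+|y|)^2}. \tag{2.3}$$

Define the matrix field $\Phi_R$ by
$$-\Delta(K_Ra)+\nabla(\chi(|y|/R)Q)=\kappa(a\mu_r-\Phi_Ra).$$
It is smooth, even, symmetric and supported in $B(0,R)$, and $|\Phi_R|\le CR^{-3}$. Integrating its definition gives $\int\Phi_R=\mathrm{Id}$. For solenoidal $w\in H^1(B(h,R))$ we obtain
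$$\int\nabla w:\nabla\big(K_R(\cdot-h)a\big)=\kappa\,a\cdot\big(\mu_r*w-\Phi_R*w\big)(h). \tag{2.4}$$
Such correctors go back to [6, 7]. A Stokes law of the form (2.4) is used in [3, Lemma 5.1].

### 2.4 Classical facts on the Stokes system

**Green's tensor.** The Dirichlet Green tensor of $\Omega$ satisfies $G(x,y)=G(y,x)^T$ and Odqvist's estimates [13, §IV.8]:
$$|G|\le C|x-y|^{-1},\qquad|\nabla_xG|+|\nabla_yG|\le C|x-y|^{-2}. \tag{2.5}$$

**The semigroup.** For $1<p<\infty$, the Leray projection $P$ is bounded on $L^p$, and the Stokes operator $A$ has domain $W^{2,p}\cap W_0^{1,p}\cap L^p_\sigma$. The semigroup $e^{-tA}$ is analytic and has maximal $L^p$ regularity [14, 15]. Put
$$\mathcal Sg(t)=\int_0^te^{-(t-s)A}Pg(s)\,ds .$$
Thus $\mathcal S$ maps $L^p((0,T)\times\Omega)$ boundedly to $W^{2,1}_p$. In particular, it maps $L^\infty$ compactly to $C([0,T];C^1(\overline\Omega))$.

For $3/2<q<\infty$, the Gagliardo–Nirenberg inequality gives $\|e^{-tA}Pg\|_\infty\le Ct^{-3/(2q)}\|g\|_q$. Hence each component of $e^{-tA}Pg(x)$ has the form $\int\Gamma_{t,x}\cdot g$ with $\Gamma_{t,x}\in L^{q'}_\sigma$. Since $\Gamma_{t,x}=e^{-tA/2}\Gamma_{t/2,x}$, this kernel vanishes on $\partial\Omega$, and
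$$\|\nabla^k\Gamma_{t,x}\|_{q'}\le Ct^{-k/2-3/(2q)}\qquad(k=0,1,2,\ t\le T). \tag{2.6}$$
Taking $q=4$, and using Gagliardo–Nirenberg once more for the first term, we get
$$\|\mathcal Sg_1(t)\|_{C^1}+\|\mathcal S(\operatorname{div}g_2)(t)\|_\infty\le C\int_0^t(t-s)^{-7/8}\big(\|g_1\|_4+\|g_2\|_4\big)ds. \tag{2.7}$$

We also use Hardy's inequality $\int|w|^2|x-h|^{-2}\le4\|\nabla w\|_2^2$ for $w\in H^1_0(\Omega)$.

## 3. Proof of Theorem 1

**Step 1: the particle velocities.** As in [1], we test the momentum equation with a field that equals a constant on one ball. We use a Green function for this field in place of a local cut-off.

Work on the maximal interval on which $|h_j-h_j^0|\le c_0\varepsilon/4$ for all $j$. Let $m(t)=\max_j|V_j(t)|$. Fix $i$ and a unit vector $a$, and put
$$\psi(x)=\kappa\int G(x,h_i+y)a\,d\mu_r(y)=K(x-h_i)a+\psi^{\rm reg}(x).$$
Then $\int\nabla u:\nabla\psi=\kappa V_i\cdot a$.

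The regular part of $G$ solves the homogeneous Stokes system in each variable and is bounded by $C/|x-y|$. Interior estimates on balls of radius $c\varepsilon$ therefore give
$$|\psi^{\rm reg}|+\varepsilon|\nabla_{x,h_i}\psi^{\rm reg}|\le Cr/\varepsilon\quad\text{on }\hat B_i .$$
Together with (2.5), this yields on all of $\Omega$
$$|\psi|\le\frac{Cr}{r+|x-h_i|},\qquad|\nabla_{x,h_i}\psi|\le\frac{Cr}{(r+|x-h_i|)^2}.$$

Let $\psi_i=\mathcal C_i\psi^{\rm reg}$ and $\psi_j=\mathcal C_j\psi$ for $j\ne i$. Then $\varphi=\psi-\sum_j\psi_j$ equals $a$ on $B_i$ and vanishes on the other balls. Put $q_j=r/(\varepsilon+|h_i-h_j|)$. By (2.1) and the separation,
$$|\psi_j|+r|\nabla\psi_j|\le Cq_j,\qquad r|\partial_t\psi_j|\le Cmq_j,\qquad\sum_jq_j\le C,\qquad\sum_jq_j^2\le Cr .$$
Consequently $\|\varphi\|_2+\|\nabla\sum_j\psi_j\|_2\le Cr$. Hardy's and Sobolev's inequalities give
$$\begin{aligned}\Big|\int u\cdot(\partial_t\varphi+u\cdot\nabla\varphi)\Big|&\le Cr\int\frac{m|u|+|u|^2}{|x-h_i|^2}+C\sum_j\frac{q_j}r\big(mr^{5/2}\|u\|_6+r^2\|u\|_6^2\big)\\&\le Cr\big(m\|\nabla u\|_2+\|\nabla u\|_2^2\big).\end{aligned}$$

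Insert $\varphi$ in (2.2), divide by $\kappa$, use (1.1), and maximize over $a$ and $i$. This gives
$$\lambda m(t)\le\lambda\max_j|V_j^0|+C+C\int_0^t(1+\|\nabla u\|_2)\,m .$$
Since $\lambda\varepsilon\to\infty$, Gronwall's lemma yields $m\le C(\max_j|V_j^0|+\lambda^{-1})=o(\varepsilon)$. The maximal interval is therefore $[0,T]$.

**Step 2: the limit.** Let $\ell=c_0\varepsilon/8$. For solenoidal $\phi\in C_c^\infty([0,T]\times\Omega)$ put
$$\phi^\varepsilon=\phi-\sum_j\Big(K_\ell(x-h_j)\phi(t,h_j)+\mathcal C_j\big(\phi-\phi(t,h_j)\big)\Big).$$
This field vanishes on the balls, and the summands have disjoint supports. By (2.1) and (2.3), uniformly in time,
$$\|\nabla\phi^\varepsilon\|_2\le C,\qquad\|\phi^\varepsilon-\phi\|_2\le C\varepsilon^2,\qquad\|\partial_t(\phi^\varepsilon-\phi)\|_2\le C(\varepsilon^2+m).$$

By (2.2), the derivative of $t\mapsto\int u\cdot\phi^\varepsilon$ is bounded in $L^{4/3}(0,T)$. Hence $\int u\cdot\phi$ is precompact in $L^2(0,T)$ for each $\phi$. Since $u$ is bounded in $L^2H_0^1$, a subsequence converges to some $\bar u$ weakly in that space and strongly in $L^2L^2$.

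In the convective term we may replace $\phi^\varepsilon$ by $\phi$. After integration by parts the error is at most $C\int_0^T\|\nabla u\|_2^2\|\phi^\varepsilon-\phi\|_3$, which tends to zero. For the viscous term, (2.4) gives
$$\int\nabla u:\nabla(\phi^\varepsilon-\phi)=\int u\cdot\kappa\sum_j\Phi_\ell(x-h_j)\phi(t,h_j)-\kappa\sum_jV_j\cdot\phi(t,h_j)+O(r\|\nabla u\|_2).$$
The field multiplying $u$ is bounded and converges weak-$*$ to $\rho_0\phi$. The second term is $O(m)$. Passing to the limit in (2.2) gives the weak form of (B). ∎

## 4. A reduced model

From now on $\alpha=1/100$. The constant $M\ge1$ is fixed, and we assume $\lambda\ge1/M$ and $Nr\le M$. Constants may depend on $M,\Omega,T,u_0$, but not otherwise on $\lambda$.

Fix a scale $\ell$ and a family $\zeta=(\zeta_i)$ in $\mathbb R^6$ with $|\zeta_i|\le M$. For a field $b$ put
$$Z_i=(X_i,W_i)=Z_t^b(\zeta_i),\qquad F_i=W_i-b(t,X_i),\qquad g[b,\zeta]=\kappa\sum_i\Phi_\ell(x-X_i)F_i,$$
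$$\mathcal T[b,\zeta]=e^{-tA}u_0+\mathcal S\big(g[b,\zeta]-b\cdot\nabla b\big).$$
The *reduced solution* with data $\zeta$ is the fixed point $b=\mathcal T[b,\zeta]$. It solves the Navier–Stokes equations with force $g[b,\zeta]$, and $\lambda\dot W_i=-F_i$. By (2.7) and the contraction principle, it exists locally in $C_tC_x^1$, is unique, and continues as long as its $C^1$ norm is bounded.

We will use the density condition
$$\#\{j:X_j(t)\in B(x,\ell)\}\le M\ell^3/r\qquad\text{for all }x,t. \tag{D}$$

**Lemma 4 (regularity).** *Suppose a reduced solution satisfies $|b|\le M$ and* (D) *on $[0,T']\subset[0,T]$. Then, on that interval,*
$$\|\partial_tb\|_{L^2L^2}+\sup_t\|b\|_{C^{1,1-\alpha}}\le C,\qquad|b(t,x)-b(s,x)|\le C|t-s|^{1-\alpha/2}.$$

*Proof.* The $W_i$ and $F_i$ are bounded, so (D) gives $|g[b,\zeta]|\le C$. Since $|b\cdot\nabla b|\le M|\nabla b|$, estimate (2.7) and the singular Gronwall lemma bound $\|b\|_{C^1}$. Now apply maximal regularity and the parabolic Sobolev embedding with $p=5/\alpha$. ∎

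Consider two families $(X_i,F_i)$ and $(\hat X_i,\hat F_i)$ with bounded forces, and put $X_i^\theta=(1-\theta)\hat X_i+\theta X_i$. Differentiating $\Phi_\ell(x-X_i^\theta)$ in $\theta$ shows that
$$\begin{aligned}&\kappa\sum_i\big(\Phi_\ell(x-X_i)F_i-\Phi_\ell(x-\hat X_i)\hat F_i\big)=g_1+\operatorname{div}g_2,\\&|g_1|+|g_2|\le\frac{Cr}{\ell^3}\sum_i\big(|X_i-\hat X_i|+|F_i-\hat F_i|\big)\int_0^11_{B(X_i^\theta,\ell)}\,d\theta .\end{aligned} \tag{4.1}$$

**Lemma 5 (stability).** *Let $b$ be the reduced solution with data $\zeta$. Let $\hat b$ be solenoidal on $[0,T]\times\Omega$, with*
$$\|\hat b\|_{C_tC^1_x}\le M,\qquad\|\hat b-\mathcal T[\hat b,\zeta]\|_\infty\le\eta ,$$
*and put $\hat Z_i=Z_t^{\hat b}(\zeta_i)$. Suppose that on $[0,T']$ we have $|b|\le M$, and that all configurations $(X_i^\theta)_i$, $0\le\theta\le1$, satisfy* (D). *Then on $[0,T']$,*
$$\|b-\hat b\|_\infty+\max_i|Z_i-\hat Z_i|\le C\eta. \tag{4.2}$$

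*Proof.* Let $U(t)=\sup_{s\le t}\|(b-\hat b)(s)\|_\infty$. Since $\hat b$ is Lipschitz, the characteristic equations give $|Z_i-\hat Z_i|+|F_i-\hat F_i|\le CU$. Use (4.1), (2.7) and the identity $b\cdot\nabla b-\hat b\cdot\nabla\hat b=\operatorname{div}(b\otimes b-\hat b\otimes\hat b)$. We obtain
$$U(t)\le\eta+C\int_0^t(t-s)^{-7/8}U(s)\,ds,$$
and hence $U\le C\eta$. ∎

**Corollary 6.** *Let $\hat b$ be as in Lemma 5. Suppose that $(\hat X_i)$ satisfies* (D) *on $[0,T]$ and that $\eta\le c\ell$ for a small constant $c$. Then $b$ exists on $[0,T]$ and satisfies* (4.2) *and the bounds of Lemma 4.*

*Proof.* While $|b-\hat b|\le1$ and $|X_i-\hat X_i|\le\ell$, Lemmas 4 and 5 apply with $M$ replaced by a fixed multiple of $M$. Estimate (4.2) improves both inequalities, so they persist up to time $T$. ∎

**Remark 7 (existence of regular solutions).** Let $f_0$ be as in Theorem 2 or Theorem 3. Consider the fields $b$ that vanish on $\partial\Omega$ and satisfy $\|b-u_0\|_{C_tC^1_x}\le1$. For small $T$, the measure $f^b=(Z_t^b)_\#f_0$ has uniformly bounded spatial density, and (1.2), respectively the support condition, holds. The map
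$$b\mapsto e^{-tA}u_0+\mathcal S\Big(\int(v-b)f^b\,dv-b\cdot\nabla b\Big)$$
is continuous and compact. By (2.7) it preserves this set of fields when $T$ is small. Schauder's theorem gives a regular solution.

## 5. Rigid balls follow the reduced model

We use three scales satisfying
$$\varepsilon/M\le\ell\le L\le\varepsilon^{1/2},\qquad L^2\le d\le\ell. \tag{5.1}$$
In particular $r\ll d$. For a reduced solution put
$$s_i^R(t)=\sum_{j\ne i,\ |X_i-X_j|\le2R}\frac r{|X_i-X_j|},$$
$$\sigma^2=\mathcal I^2+\ell^{4-2\alpha}+\int_0^Tr\sum_i(s_i^\ell)^2dt,\qquad\tau=L^{-1/2}\sigma+L^{2-\alpha}+\max_i\int_0^Ts_i^L\,dt .$$

**Proposition 8.** *Let $b$ be a reduced solution on $[0,T]$ with data $\zeta_i=(h_i^0,V_i^0)$. Suppose that $|b|\le M$, that* (D) *holds, and that for all $t$,*
$$|X_i-X_j|\ge d\quad(i\ne j),\qquad B(X_i,3L)\subset\Omega .$$
*There is $c>0$ such that, if $\sigma\le r^{1/2}$ and $\tau\le cd$, then every weak solution satisfies*
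$$\|u-b\|_{L^\infty L^2}\le C\sigma,\qquad\max_i\big(|h_i-X_i|+|V_i-W_i|\big)\le C\tau\le d/8 .$$

*Proof.* We work on the maximal interval on which $|h_i-X_i|\le d/4$ for all $i$. On it, $|h_i-h_j|$ is comparable to $|X_i-X_j|$, and (2.2) applies. Every ball of radius $R\ge\ell$ contains at most $CR^3/r$ of the points $h_j$ or $X_j$. In particular, $s_i^\ell\le s_i^L\le CL^3/d\le C$.

Put
$$k_j(x)=\frac r{r+|x-h_j|}1_{B(h_j,\ell)}(x),\qquad k=\sum_jk_j .$$
At most one $h_j$ lies within $d/4$ of a given point, so $k\le1+C\ell^3/d\le C$. The supports of the $k_j$ overlap at most $C\ell^3/r$ times, and $\|k_j\|_2^2\le Cr^2\ell$. Thus, for any numbers $a_j$,
$$\Big\|\sum_ja_jk_j\Big\|_2\le C\ell^2\Big(r\sum_ja_j^2\Big)^{1/2}. \tag{5.2}$$
In particular, $\|k\|_2\le C\ell^2$.

**Step 1: an approximate solution attached to the true balls.** By Lemma 4, $F_i$ is bounded in $C^{1-\alpha/2}([0,T])$. Extend it constantly outside $[0,T]$ and mollify at time scale $\ell^2$. The result $\tilde F_i$ satisfies
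$$|\tilde F_i-F_i|\le C\ell^{2-\alpha},\qquad|\tilde F_i'|\le C\ell^{-\alpha}.$$
Write $K^j=K_\ell(x-h_j)$ and define
$$v_i=b+\sum_{j\ne i}K^j\tilde F_j+\tilde F_i-W_i,\qquad z_i=K^i\tilde F_i-\mathcal C_iv_i,\qquad\tilde u=b+\sum_iz_i .$$
Then $\tilde u=W_i$ on $B_i$, so $\tilde u$ is admissible in (2.2). Since $F_i-W_i=-b(t,X_i)$, we have on $\hat B_i$
$$|v_i|+r|\nabla v_i|\le C\big(|h_i-X_i|+\ell^{2-\alpha}+s_i^\ell\big)\le C. \tag{5.3}$$
It follows that
$$|z_i|\le Ck_i,\qquad|\tilde u-b|\le Ck,\qquad|\tilde u|+r|\nabla\tilde u|\le C. \tag{5.4}$$

**Step 2: relative energy.** Put $w=u-\tilde u$ and $e_i=V_i-W_i$, and let
$$\mathcal E=\tfrac12\|w\|_2^2+\tfrac{\lambda\kappa}2\sum_i|e_i|^2,\qquad\mathcal H=r\sum_i|h_i-X_i|^2 .$$
Then $r\sum|e_i|^2\le C\mathcal E$ and $\mathcal H(t)\le C\int_0^t\mathcal E$. Initially $e_i=0$ and $\|w\|_2\le C\sigma$.

Subtract (2.2) with $\varphi=\tilde u$ from (1.1), and add the change of $\frac12\|\tilde u\|_2^2+\frac{\lambda\kappa}2\sum|W_i|^2$. We drop the rotational energy at time $t$; its initial value is at most $C\mathcal I^2$. This gives
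$$\mathcal E(t)+\int_0^t\|\nabla w\|_2^2\le C\sigma^2-\int_0^t\mathcal R,$$
where
$$\mathcal R=\int(\partial_t\tilde u+u\cdot\nabla\tilde u)\cdot w+\int\nabla\tilde u:\nabla w-\kappa\sum_jF_j\cdot e_j .$$

The mean of $w$ over $\partial B_j$ is $e_j$. Write $w_\ell=\Phi_\ell*w$. By the equation for $b$ and (2.4), $\mathcal R=I_1+\dots+I_5$, where
$$\begin{aligned}
I_1&=\int((u-b)\cdot\nabla b)\cdot w+\sum_j\int K^j\tilde F_j'\cdot w,\\
I_2&=\kappa\sum_j\Big(F_j\cdot\big(w_\ell(X_j)-w_\ell(h_j)\big)+(\tilde F_j-F_j)\cdot\big(e_j-w_\ell(h_j)\big)\Big),\\
I_3&=-\sum_j\int\nabla\mathcal C_jv_j:\nabla w,\\
I_4&=\sum_j\int((u-V_j)\cdot\nabla z_j)\cdot w,\\
I_5&=-\sum_j\int\mathcal C_j(D_jv_j)\cdot w .
\end{aligned}$$

By (5.2) and (5.4),
$$|I_1|\le C\|w\|_2^2+C\ell^{2-\alpha}\|w\|_2 .$$

For $I_2$ we use
$$|w_\ell(X_j)-w_\ell(h_j)|\le C|h_j-X_j|\,\ell^{-3/2}\|\nabla w\|_{L^2(B(X_j,2\ell))},\qquad|w_\ell(h_j)|\le C\ell^{-3/2}\|w\|_{L^2(B(X_j,2\ell))}.$$
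The Cauchy–Schwarz inequality and (D) then give
$$|I_2|\le C\mathcal H^{1/2}\|\nabla w\|_2+C\ell^{2-\alpha}\mathcal E^{1/2}.$$

The balls $\hat B_j$ are disjoint, so (2.1) and (5.3) give
$$|I_3|\le C\Big(\mathcal H+\ell^{4-2\alpha}+r\sum_j(s_j^\ell)^2\Big)^{1/2}\|\nabla w\|_2 .$$

In $I_4$ we move the derivative onto $w$. Using $|u|\le C+|w|$, $k\le C$ and (5.2), we get
$$|I_4|\le C\big(\|w\|_2+\ell^2(1+\mathcal E^{1/2})\big)\|\nabla w\|_2 .$$

For $I_5$, note that $\sum_{n\ne j}|\nabla K^n|\le C\ell^3/d^2\le C/\ell$ on $\hat B_j$. Also $\max_n|V_n|\le C(1+r^{-1/2}\mathcal E^{1/2})$. Therefore
$$|D_jv_j|\le|\partial_tb|+C\ell^{-1}(1+r^{-1/2}\mathcal E^{1/2})\quad\text{on }\hat B_j .$$
The set $\bigcup_j\hat B_j$ has measure at most $Cr^2$. The $L^2$ norm of $w$ on it is thus at most $Cr^{2/3}\|w\|_6\le C\ell^2\|\nabla w\|_2$. Since $r^{1/2}\le C\ell$, we obtain
$$|I_5|\le C\ell^2\big(1+\|\partial_tb\|_2+\mathcal E^{1/2}\big)\|\nabla w\|_2 .$$

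Altogether,
$$|\mathcal R|\le\tfrac12\|\nabla w\|_2^2+C(\mathcal E+\mathcal H)+C\ell^{4-2\alpha}(1+\|\partial_tb\|_2^2)+Cr\sum_j(s_j^\ell)^2 .$$
Gronwall's lemma yields
$$\mathcal E(t)+\int_0^t\|\nabla w\|_2^2\le C\sigma^2. \tag{5.5}$$
Hence $\|u-b\|_2\le C\sigma$. Since $\sigma\le r^{1/2}$, it also follows that $\max_j|V_j|\le C$.

**Step 3: the drag on one ball.** Fix $i$ and a unit vector $a$. Put
$$y=x-h_i,\qquad\psi=K_L(y)a,\qquad\varphi=\psi-\sum_{j\ne i}\mathcal C_j\psi .$$
Then $\varphi=a$ on $B_i$ and $\varphi=0$ on the other balls. Only indices $j\ne i$ with $|X_i-X_j|\le2L$ contribute, and the sums below run over these. With $q_j=r/|X_i-X_j|$,
$$|\mathcal C_j\psi|+r|\nabla\mathcal C_j\psi|+r|\partial_t\mathcal C_j\psi|\le Cq_j,\qquad\sum_jq_j=s_i^L,\qquad\sum_jq_j^2\le\frac rd\,s_i^L .$$

By (2.2) and (2.4),
$$\Big[\lambda V_i\cdot a+\kappa^{-1}\!\int u\cdot\varphi\Big]_0^t=\int_0^ta\cdot\big(\Phi_L*u(h_i)-V_i\big)+\kappa^{-1}\int_0^t(J_1+J_2+J_3), \tag{5.6}$$
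where
$$J_1=\int u\cdot((u-V_i)\cdot\nabla\psi),\qquad J_2=\sum_j\int\nabla u:\nabla\mathcal C_j\psi,\qquad J_3=-\sum_j\int u\cdot(\partial_t+u\cdot\nabla)\mathcal C_j\psi .$$
We estimate the terms in turn.

Since $|\varphi|\le Cr|y|^{-1}1_{|y|\le2L}$,
$$\kappa^{-1}\Big|\int u\cdot\varphi\Big|\le C(L^2+L^{1/2}\|w\|_2).$$

The kernel $\Phi_L$ is even with integral $\mathrm{Id}$, and $\int_{|y|\le L}k\le C(L^3/r)\,r\ell^2$. By Lemma 4, (5.4) and Sobolev's inequality,
$$|\Phi_L*u(h_i)-b(X_i)|\le C\big(|h_i-X_i|+L^{2-\alpha}+\ell^2+L^{-1/2}\|\nabla w\|_2\big).$$

We have $\int(u-V_i)\cdot\nabla\psi=0$, so the first factor $u$ in $J_1$ may be replaced by $u-b(h_i)$. Hölder's inequality gives $\int_{|y|\le L}k_n(r+|y|)^{-2}\le Cr|\log r|$ for every $n$, and at most $CL^3/r$ indices $n$ contribute. Using $L|\log r|\le C$ and Hardy's inequality, we find
$$\kappa^{-1}|J_1|\le C\int_{|y|\le L}\frac{|y|+k+|w|+|w|^2}{(r+|y|)^2}\le C\big(L^2+L^{1/2}\|\nabla w\|_2+\|\nabla w\|_2^2\big).$$

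Finally, by (5.4),
$$\kappa^{-1}|J_2|\le C\sum_jq_j\big(1+r^{-1/2}\|\nabla w\|_{L^2(\hat B_j)}\big)\le Cs_i^L+C(s_i^L/d)^{1/2}\|\nabla w\|_2,$$
$$\kappa^{-1}|J_3|\le C\sum_j\frac{q_j}{r^2}\int_{\hat B_j}(1+|w|^2)\le Cs_i^L\big(r+\|\nabla w\|_2^2\big).$$

Subtract $\lambda[W_i\cdot a]_0^t=\int_0^ta\cdot(b(X_i)-W_i)$ from (5.6). Using (5.5), $s_i^L\le C$ and $\int_0^Ts_i^L\le\tau\le d$, we arrive at
$$\lambda|e_i(t)|\le C\tau+C\int_0^t\big(|e_i|+|h_i-X_i|\big).$$
Since $h_i-X_i=\int_0^te_i$ and $\lambda\ge1/M$, Gronwall's lemma gives $|e_i|+|h_i-X_i|\le C\tau$. For small $c$ this is at most $d/8$. The maximal interval is therefore $[0,T]$. ∎

## 6. Proof of Theorem 2

Take $\ell=L=d=c_0c_1\varepsilon/10$ and $\zeta_i=(h_i^0,V_i^0)$. Let $b$ be the reduced solution, and take $\hat b=\bar u$ in Lemma 5. The flows $Z^b$ and $Z^{\hat b}$ use the actual parameter $\lambda$.

We use continuous dependence for the variational equation of the flow. It provides $\eta_0>0$ such that, for small $\varepsilon$ and as long as $\|b-\bar u\|_{C_tC^1_x}\le\eta_0$, each map
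$$x\mapsto(1-\theta)X_t^{\hat b}(x,v_0(x))+\theta X_t^b(x,v_0(x)),\qquad0\le\theta\le1,$$
differs from $\bar X_t(x,v_0(x))$ by a map with Lipschitz constant at most $c_1/2$. These maps therefore satisfy (1.2) with constant $c_1/2$. They also fix $\partial\Omega$ pointwise.

Replacing $v_0(h_i^0)$ by $V_i^0$ changes each trajectory by $o(\varepsilon)$. On this time interval, the points $X_i^\theta$ thus stay at distance at least $4\ell$ from each other and from $\partial\Omega$. In particular they remain in $\Omega$ and satisfy (D). For $\theta=0$ this holds on all of $[0,T]$.

It follows that $g[\bar u,\zeta]$ is bounded. It converges to $\bar g$ in distributions, because $\kappa\sum\delta_{\zeta_i}\rightharpoonup f_0$ and the flows converge. By the compactness of $\mathcal S$,
$$\|\bar u-\mathcal T[\bar u,\zeta]\|_\infty=\|\mathcal S(\bar g-g[\bar u,\zeta])\|_\infty\to0 .$$
On the interval above, Lemma 5 gives $\|b-\bar u\|_\infty\to0$. Lemma 4 and interpolation then give $\|b-\bar u\|_{C_tC^1_x}\to0$. Hence that interval is $[0,T]$.

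Now $s_i^\ell=s_i^L=0$, so $\sigma=o(\varepsilon^{3/2})$ and $\tau=o(\varepsilon)$. Proposition 8 proves the convergence.

If $v_0=0$ and $\lambda_*=\infty$, then $\bar Z_t(x,0)=(x,0)$. Thus (1.2) holds and (VNS) reduces to (B). This proves (a).

If $v_0=0$ and $\lambda_*<\infty$, Remark 7 provides $\bar u$ for short times. As $t\to0$,
$$\bar X_t(x,0)=x+O(t^2),\qquad\bar W_t(x,0)=tu_0(x)/\lambda_*+o(t).$$
Therefore
$$\int(\bar g+\rho_0\bar u)(t)\cdot u_0=\frac t{\lambda_*}\int\rho_0|u_0|^2+o(t).$$
The left side would vanish if $\bar u$ solved (B). This proves (b). ∎

## 7. Proof of Theorem 3

### 7.1 Close encounters of characteristics

**Lemma 9.** *Let $\|b\|_{C_tC^1_x}\le M$, and put $y(t)=X_t^b(\zeta)-X_t^b(\zeta_*)$ for $\zeta,\zeta_*\in\mathbb R^6$.*

*(i) For $\zeta\ne\zeta_*$, we have $|\{t\le T:|y(t)|\le R\}|\le CR/|\zeta-\zeta_*|$.*

*(ii) If $|\zeta_*|\le M$ and $\zeta$ has law $f_0/\gamma$, then $\mathbb P(\min_t|y|\le R)\le CR^2$.*

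*(iii) If $\zeta$ is uniform in a ball $B(\zeta_0,\xi)\subset\mathbb R^6$ and $R\le\xi$, then $\mathbb P(\min_t|y|\le R)\le C(R/\xi)^2$.*

*Proof.* The maps $Z_t^b$ are uniformly bi-Lipschitz.

(i) Let $q=|\zeta-\zeta_*|$. Then $cq\le|y|+|\dot y|\le Cq$ and $|\ddot y|\le Cq$. We may assume $R\le cq/2$. If $|y(t_0)|\le R$, then $|\dot y(t_0)|\ge cq/2$. On an interval of fixed length around $t_0$, the component of $\dot y$ along $\dot y(t_0)$ stays above $cq/4$. Within that interval, $|y|\le R$ for a time at most $CR/q$. A bounded number of such intervals covers the set in question.

For (ii) and (iii) we use
$$1_{\{\min|y|\le R\}}\le1_{\{|y(0)|\le2R\}}+\frac1R\int_0^T|\dot y|\,1_{\{|y|\le2R\}}\,dt. \tag{7.1}$$

(ii) Here $\dot y$ is bounded and $X_t^b(\zeta)$ has a bounded density. Take expectations in (7.1).

(iii) Now $X_t^b(\zeta)$ has density at most $C\xi^{-3}$. With $q=|\zeta_0-\zeta_*|$ we have $|\dot y|\le C(q+\xi)$. The event $|y(t)|\le2R$ forces $|X_t^b(\zeta_0)-X_t^b(\zeta_*)|\le C\xi$. By (i), this restricts $t$ to a set of measure at most $C\min(1,\xi/q)$. The expectation of the right side of (7.1) is therefore at most $C(R/\xi)^3(1+\xi/R)$. ∎

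### 7.2 The independent sample

Here $\kappa=\gamma/N$. Set
$$\ell=N^{-1/3}\log N,\qquad L=N^{-4/15},\qquad d=N^{-0.52},$$
$$\xi=d\log^3N,\qquad R_1=N^{-1/2}\log^2N,\qquad R_2=N^{-0.47}.$$
For large $N$, these scales satisfy (5.1), and $\xi\le N^{-0.51}$. Let $\bar Z_i=(\bar X_i,\bar W_i)=Z_t^{\bar u}(\zeta_i)$ and $\bar y_{ij}=\bar X_i-\bar X_j$. Put
$$\Theta(y)=|y|^{-2}1_{|y|\le3\ell}+d^{-2}1_{|y|\le R_1}.$$

**Lemma 10.** *There is an event $\mathcal G$ with $\mathbb P(\mathcal G)\to1$ on which the following hold.*

1. *The points $\bar X_i$ satisfy* (D) *with a fixed constant.*
2. *$|\zeta_i-\zeta_j|\ge N^{-0.35}$ for all $i\ne j$.*
3. *For $R\in\{R_1,R_2\}$ and each $i$, at most $CNR^2$ indices $j$ satisfy $\min_t|\bar y_{ij}|\le2R$.*
4. *$\int_0^T\sum_{i\ne j}\Theta(\bar y_{ij})\,dt\le N^2\ell\log N$.*
5. *$\|\bar u-\mathcal T[\bar u,\zeta]\|_\infty\le CN^{-1/2}\log N$.*

*Proof.* The $\bar X_i(t)$ are independent, with bounded densities and bounded speeds. Since $N\ell^3=\log^3N$, item 1 follows from Chernoff's inequality on a space-time grid of mesh $c\ell$.

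Item 2 fails with probability at most $CN^2N^{-2.1}$. For item 3, condition on $\zeta_i$ and apply Lemma 9(ii) and Chernoff's inequality, noting that $NR^2\ge\log^4N$. Item 4 follows from Markov's inequality, since $\int\Theta\le C(\ell+R_1^3/d^2)\le C\ell$.

For item 5, put $Y_i=\mathcal S\big(\Phi_\ell(\cdot-\bar X_i)(\bar W_i-\bar u(\bar X_i))\big)$. Then
$$\bar u-\mathcal T[\bar u,\zeta]=\mathcal S(\bar g-\Phi_\ell*\bar g)-\frac\gamma N\sum_i(Y_i-\mathbb EY_i).$$

The force $\bar g$ is bounded and supported away from $\partial\Omega$. By Taylor's formula and (2.6) with $q=10$,
$$\|\Phi_\ell*\Gamma_{t,x}-\Gamma_{t,x}\|_{L^{10/9}(\operatorname{supp}\bar g)}\le C\min(1,\ell^2/t)\,t^{-3/20}.$$
Integrating in time bounds the first term by $C\ell^{1.7}\le CN^{-1/2}$.

Next, (2.6) with $q=8/5$ gives
$$\|Y_i\|_\infty\le C\|\Phi_\ell\|_{8/5}\le C\ell^{-9/8}\le CN^{3/8}. \tag{7.2}$$
With $q=2$ and Minkowski's inequality, it gives
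$$(\mathbb E|Y_i(t,x)|^2)^{1/2}\le C\int_0^t\big\||\Phi_\ell|*|\Gamma_{s,x}|\big\|_2\,ds\le C\int_0^Ts^{-3/4}ds\le C .$$
By Bernstein's inequality, at a fixed point $(t,x)$ the centred average exceeds $N^{-1/2}\log N$ with probability at most $Ce^{-c\log^2N}$. By maximal regularity, the space-time $C^{1/2}$ norm of $Y_i$ is at most $C\ell^{-3}\le CN$. A union bound over a grid of mesh $N^{-4}$ finishes the proof. ∎

On $\mathcal G$, Corollary 6 shows that the reduced solution $b$ with data $\zeta$ exists on $[0,T]$, is bounded in $C_tC^1_x$, and satisfies
$$\|b-\bar u\|_\infty+\max_i|Z_i-\bar Z_i|\le CN^{-1/2}\log N=o(R_1). \tag{7.3}$$
Let $\Lambda\ge1$ be a deterministic Lipschitz bound for the maps $Z_t^b$ on $\mathcal G$. Call $i\ne j$ *neighbours* if $\min_t|X_i-X_j|\le3\Lambda\xi$. Call $i$ *bad* if it has a neighbour.

### 7.3 There are few bad particles

Let $b^{(i)}$ be the reduced solution with data $(\zeta_j)_{j\ne i}$ and the same parameters $r,\lambda,\ell$. It is independent of $\zeta_i$. So is the event $\mathcal G_i$ that $b^{(i)}$ exists on $[0,T]$ with $C_tC^1_x$ norm below a large fixed constant.

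On $\mathcal G$, the computation in (7.2) gives
$$\|b-\mathcal T[b,(\zeta_j)_{j\ne i}]\|_\infty=\kappa\|\mathcal S(\Phi_\ell(\cdot-X_i)F_i)\|_\infty\le CN^{-5/8}.$$
By Corollary 6, $\mathcal G\subset\mathcal G_i$, and $\|b^{(i)}-b\|_\infty\le CN^{-5/8}=o(\xi)$ on $\mathcal G$. If $i$ is bad, it follows that
$$\min_t\big|X_t^{b^{(i)}}(\zeta_i)-X_t^{b^{(i)}}(\zeta_j)\big|\le4\Lambda\xi\quad\text{for some }j\ne i .$$

Condition on $(\zeta_j)_{j\ne i}$ and apply Lemma 9(ii) on $\mathcal G_i$. This gives $\mathbb P(\mathcal G\cap\{i\text{ bad}\})\le CN\xi^2$. The number $n$ of bad indices therefore satisfies
$$\mathbb E(n1_{\mathcal G})\le CN^{0.96}\log^6N .$$
With probability tending to one, $\mathcal G$ holds and $n\le N^{0.97}$. We fix such a sample. The rest of the proof is deterministic.

### 7.4 Removing the close encounters

Keep the field $b$ frozen, and set $\zeta_i'=\zeta_i$ if $i$ is not bad. Treat the bad indices one at a time. For each, choose $\zeta_i'\in B(\zeta_i,\xi)$ so that $X_t^b(\zeta_i')$ stays more than $2d$ away from the current trajectories of all neighbours of $i$.

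Such a choice exists. By (7.3) and item 3 of Lemma 10, $i$ has at most $C\log^4N$ neighbours. By Lemma 9(iii), each of them excludes a fraction at most $C(d/\xi)^2=C\log^{-6}N$ of the ball.

Two neighbours are both bad, and they are separated when the second of them is treated. Two particles that are not neighbours remain at distance at least $\Lambda\xi>2d$. Thus
$$|X_t^b(\zeta_i')-X_t^b(\zeta_j')|>2d\qquad\text{for all }i\ne j\text{ and }t\le T .$$

We now restore the coupling. By (4.1), $g[b,\zeta]-g[b,\zeta']=g_1+\operatorname{div}g_2$, where $|g_1|+|g_2|$ is bounded by $C\xi$ in $L^\infty(\Omega)$ and by $C\xi n/N$ in $L^1(\Omega)$. By interpolation and (2.7),
$$\|b-\mathcal T[b,\zeta']\|_\infty\le C\xi(n/N)^{1/4}\le Cd\,N^{-0.0075}\log^3N=o(d).$$
Corollary 6 yields a reduced solution $b'$ on $[0,T]$ with data $\zeta'$. Its trajectories $Z_i'=(X_i',W_i')$ lie within $o(d)$ of $Z_t^b(\zeta_i')$. Consequently $y_{ij}=X_i'-X_j'$ satisfies $|y_{ij}|\ge d$, and (7.3) holds for $b'$ and $Z_i'$. In particular, $(X_i')$ satisfies (D) and stays in a fixed compact subset of $\Omega$.

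### 7.5 Conclusion

It remains to estimate $\sigma$ and $\tau$ for $b'$. Since $|y_{ij}-\bar y_{ij}|=o(R_1)$ and $|y_{ij}|\ge d$,
$$|y_{ij}|^{-2}1_{|y_{ij}|\le2\ell}\le C\Theta(\bar y_{ij}).$$
By the Cauchy–Schwarz inequality, (D) and item 4 of Lemma 10,
$$\int_0^Tr\sum_i(s_i^\ell)^2\le C\ell^3r^2\int_0^T\sum_{i\ne j}\Theta(\bar y_{ij})\le C\ell^4\log N .$$
Hence $\sigma\le C\ell^{2-\alpha}\le r^{1/2}$.

We split $\int_0^Ts_i^L$ according to the size of $|y_{ij}|$.

- The terms with $\ell\le|y_{ij}|\le2L$ contribute at most $CL^2$, by (D) and a dyadic decomposition.
- The terms with $R_2\le|y_{ij}|<\ell$ contribute at most $C\ell^3/R_2=CN^{-0.53}\log^3N$.
- By item 3 of Lemma 10, at most $CNR_2^2=CN^{0.06}$ indices $j$ ever satisfy $|y_{ij}|<R_2$. By item 2, $|\zeta_i'-\zeta_j'|\ge\frac12N^{-0.35}$, so by Lemma 9(i) each does so for a time at most $CN^{-0.12}$. Each summand is at most $r/d\le CN^{-0.48}$. These terms contribute at most $CN^{-0.54}$.

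Finally, $L^{-1/2}\sigma\le CN^{-0.53}\log^2N$ and $L^{2-\alpha}\le N^{-0.53}$. Therefore
$$\tau\le CN^{-0.53}\log^3N=o(d).$$
Proposition 8 now applies to every weak solution with the stated data. The centres stay at least $d/2\gg r$ apart and away from $\partial\Omega$, so there are no collisions. Combining the estimates of Proposition 8 with (7.3) for $b'$ and $Z_i'$ proves Theorem 3. ∎
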